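# Extremal laws for the non-backtracking spectrum of sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The non-backtracking matrix of the Erdős–Rényi graph $G(n,d/n)$ is a real non-Hermitian random matrix. Apart from the Perron eigenvalue, its spectrum is asymptotically confined to the disk of radius $\sqrt d$. For every fixed $d>1$ we find the limit law of its extreme real eigenvalues. They leave the disk with limiting probability about $0.31$, by an amount of order $n^{-1/3}$ given by the square root of a Tracy–Widom variable. We also prove Airy statistics at the edge of the Bethe Hessian for general sparse degree sequences, and confine the complex eigenvalues to within $O(n^{-1/3}\log^{2/5}n)$ of the disk.

## 1. Introduction

Hashimoto (1989) attached to a graph its non-backtracking matrix $B$. It is indexed by directed edges, and $B_{ef}=1$ when $f$ continues $e$ without reversing it. For $G(n,d/n)$ with $d>1$ fixed, Bordenave, Lelarge and Massoulié (2018) proved that $B$ has one eigenvalue near $d$, and that all others have modulus at most $\sqrt d+o(1)$. The real eigenvalues outside this disk are the ones used to detect communities [Krzakala et al. (2013)]. We know of no earlier limit law for how far they stick out when there is nothing to detect.

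For dense real matrices the model result is that of Rider and Sinclair (2014). They found separate limit laws for the largest real and largest complex eigenvalues of the real Ginibre ensemble, and raised the question of universality. Cipolloni, Erdős and Xu (2023) proved the Gumbel law for complex i.i.d. entries, and He (2023) proved edge universality for digraphs of polynomially growing degree. For digraphs of bounded degree the edge has been located to first order [Coste (2021), He and Huang (2026), Coste and Zhu (2026)]. The closest earlier result is the Tracy–Widom law of Huang, McKenzie and Yau (2024) for random regular graphs. In that case $B$ is equivalent to the adjacency matrix. For irregular graphs it is not.

Let $a_1>a_2>\cdots$ be the $\mathrm{Airy}_1$ process, the limit of $n^{2/3}(\lambda_k-2)$ for the GOE with off-diagonal variance $1/n$. Let $F_{\mathrm{TW}}$ be the distribution function of $a_1$. Our main result is the following.

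**Theorem 1.1.** Fix $d>1$ and let $B$ be the non-backtracking matrix of $G(n,d/n)$. Let $\lambda_+$ be its largest real eigenvalue other than the Perron eigenvalue, and $\lambda_-$ its smallest real eigenvalue. Then
$$
\Big(n^{1/3}\big(\lambda_+/\sqrt d-1\big)_+,\ n^{1/3}\big(-\lambda_-/\sqrt d-1\big)_+\Big)\Rightarrow\Big(\sqrt{(a_1)_+},\ \sqrt{(a_1')_+}\Big),
$$
where $a_1'$ is an independent copy of $a_1$. The probability that the Perron eigenvalue is the only real eigenvalue outside $[-\sqrt d,\sqrt d]$ tends to $F_{\mathrm{TW}}(0)^2\approx0.69$.

This follows from two theorems on graphs with prescribed degrees $d_1,\dots,d_n$. Put
$$
N=\sum d_v,\qquad \mu=\frac1N\sum d_v(d_v-1),\qquad \tau=\mu^{-3/2}\sum d_v(d_v-1)(d_v-2).
$$
Assume that $N$ is even and that, for a fixed $c>0$,
$$
\max d_v\le\log n,\qquad N\ge cn,\qquad \sum d_v^3\le n/c,\qquad \mu\ge1+c. \tag{1.1}
$$
Then $\tau\asymp N\asymp n$. The graph is drawn either from the configuration model or uniformly from the simple graphs with these degrees. With $A$ the adjacency matrix and $D$ the degree matrix, the Bethe Hessian is
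$$
H(z)=(1-z^2)I-zA+z^2D.
$$
By the Ihara–Bass formula, for $0<|z|<1$ it is singular exactly when $1/z$ is an eigenvalue of $B$. The scalings are
$$
z_\pm(x)=\pm\frac1{\sqrt\mu}\Big(1-\frac{\tau^{2/3}}Nx\Big),\qquad E(y)=\frac{(\mu-1)\tau^{1/3}}{\sqrt\mu\,N}\,y,\qquad \xi_0=(\log N)^{2/5}.
$$
For real $x$, list the eigenvalues of $H(z_\pm(x))$ in increasing order, omitting the smallest one when the sign is $+$. Write them as $E(x^2-a_k^\pm(x))$, $k\ge1$.

**Theorem 1.2.** The sequences $(a_k^+(0))$ and $(a_k^-(0))$ converge jointly, in finite-dimensional distributions, to two independent $\mathrm{Airy}_1$ processes. For each $k$,
$$
\sup_{|x|\le\xi_0}|a_k^\pm(x)-a_k^\pm(0)|\to0\quad\text{in probability.}
$$
With probability tending to one, the omitted eigenvalue is negative for all $|x|\le\xi_0$.

**Theorem 1.3.** With probability tending to one, exactly one eigenvalue of $B$ has modulus at least $1/z_+(\xi_0)=\sqrt\mu+O(n^{-1/3}\log^{2/5}n)$.

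To deduce Theorem 1.1, condition on the degrees of $G(n,d/n)$. With high probability they satisfy (1.1), and $\mu=d+O_{\mathbb P}(n^{-1/2})$, $N/\tau^{2/3}\sim n^{1/3}$. The points $\pm\sqrt d$ therefore correspond to $x=o(1)$. By Theorem 1.3, the relevant real eigenvalues are the numbers $1/z_\pm(x)$ with $x<\xi_0$ and $a_k^\pm(x)=x^2$ for some $k$. By Theorem 1.2 there are none if $a_1^\pm(0)<0$, and otherwise the largest solution is $\sqrt{a_1^\pm(0)}+o(1)$. Both statements hold outside an event of vanishing probability, since $F_{\mathrm{TW}}$ is continuous. The same substitution gives a Tracy–Widom law for a symmetric operator on $G(n,d/n)$ at constant degree.

**Corollary 1.4.** Let $h_1\le h_2\le\cdots$ be the eigenvalues of $(d-1)I-\sqrt d\,A+D$ for $G(n,d/n)$. Then $n^{2/3}h_{k+1}/(d-1)\Rightarrow-a_k$, jointly in $k$.

Saade, Krzakala and Zdeborová (2014) proposed counting communities by the negative eigenvalues of this matrix. Stephan and Zhu (2024) justified the proposal, for $d\ge2$, with a small negative cutoff. The corollary shows that a cutoff is needed: without one the count is wrong with limiting probability $1-F_{\mathrm{TW}}(0)\approx0.17$. For regular graphs, Theorem 1.2 recovers the limit laws of Huang, McKenzie and Yau, without their error rate. Their results are not used in the proof.

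The proof reveals the edges one at a time and removes each by a Schur complement. It stops when $N^{2/3+\epsilon}$ half-edges remain. By then the problem has become dense, and it depends only on three traces, which have changed in a predictable way. The method of moments, with paths of length about $N^\epsilon$, then compares it with a GOE of size about $N^{3\epsilon}$. Our treatment of short cycles follows Friedman (2008) and Bordenave (2020). The diagram count and the use of Laplace transforms follow Soshnikov (1999) and Feldheim and Sodin (2010). A different edge-by-edge flow appears in Henheik and Knowles (2026).

The elimination is set up in Section 2 and analyzed in Section 3. Section 4 contains the moment computation. Sections 5 and 6 prove Theorems 1.3 and 1.2, and Section 7 lists open questions.

## 2. Determinants

We write $\|\cdot\|_p$ for Schatten norms. *With very high probability* (w.v.h.p.) means with probability $1-O(N^{-D})$ for every $D$. Let $m_0$ be an even integer nearest to $N^{2/3+\epsilon}$, and set
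$$
L=m_0/\tau^{2/3},\qquad \nu=L^{\epsilon'},\qquad \beta=N^{-1/3000},\qquad K=\log^2N.
$$
Exponents $C$ in $L^C$ and $\nu^C$ are absolute constants. We fix $\epsilon$, and then $\epsilon'$, so small that $L^C\le\beta^{-1/2}$ and $\nu^C\le L^{1/200}$ for all the exponents that occur. The complex parameters $(z,E)$ range over
$$
\mathcal P=\big\{|\mu|z|^2-1|\le N^{-1/3}\log^3N,\ \ |E|\le N^{-2/3}\log^3N\big\}.
$$
We work in the configuration model until the end of Section 6.

### 2.1. Half-edges

Let $P$ be the $N\times N$ matrix of a uniform perfect matching of the half-edges. Let $\Omega$ be the $N\times n$ incidence matrix of half-edges and vertices. Then $A=\Omega^{\mathsf T}P\Omega$, $D=\Omega^{\mathsf T}\Omega$ and $B=P(\Omega\Omega^{\mathsf T}-I)$. Put
$$
T^0=z(\vartheta\,\Omega\Omega^{\mathsf T}-I),\qquad \vartheta=\frac{1-z^2}{1-z^2-E}.
$$
Since $(P+z)^{-1}=(P-z)/(1-z^2)$,
$$
\det(I-PT^0)=(1-z^2)^{N/2}(1-z^2-E)^{-n}\det(H(z)-E). \tag{2.1}
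$$

In any dimension $m$, let $\mathbf e=\mathbf 1/\sqrt m$ and $\Pi=I-\mathbf e\mathbf e^{\mathsf T}$. Set $\bar t=\mathbf e^{\mathsf T}T^0\mathbf e$. It equals $z\mu$ when $E=0$, and $|1-\bar t|$ is bounded below on $\mathcal P$. The Schur complement of $P-T^0$ in the direction $\mathbf e$ gives
$$
\det(I-PT^0)=(1-\bar t)\det(I-PM_N),\qquad M_N=\Pi T^0\Pi+\frac{\Pi T^0\mathbf e\mathbf e^{\mathsf T}T^0\Pi}{1-\bar t}. \tag{2.2}
$$
The matrix $T_N=M_N+\mathbf e\mathbf e^{\mathsf T}$ is complex symmetric, with row sums one. It differs from $T^0$ by a matrix of rank at most two with entries $O(\log^2N/N)$.

### 2.2. Elimination

Suppose $m$ half-edges are still unmatched. Let $T=T_m=M+\mathbf e\mathbf e^{\mathsf T}$ be the current symmetric matrix, with row sums one, and let $P$ be their matching. Choose a half-edge $i$ and reveal its partner $j$, which is uniform among the others. We call $I=\{i,j\}$ the *pivot*. With $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, define
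$$
T'=T_{m-2}=T_{I^cI^c}+T_{I^cI}\,\mathsf C\,T_{II^c},\qquad \mathsf C=(\sigma-T_{II})^{-1}. \tag{2.3}
$$
Then $P'-T'$ is a Schur complement of $P-T$, so $T'$ again has row sums one. On $\mathbf 1^\perp$, the determinant of a symmetric $m\times m$ matrix with zero row sums is $m$ times any principal cofactor. Hence
$$
\det(I-PM)=\frac m{m-2}\big[(1-T_{ij})^2-T_{ii}T_{jj}\big]\det(I-P'M'). \tag{2.4}
$$

It remains to say how $i$ is chosen. Let $\ell=\lfloor\log N/(1000\log\mu)\rfloor$. A *short walk* from $a$ to $b$ is a non-backtracking walk that enters through the unmatched half-edge $a$, visits $k\le\ell$ vertices along revealed edges, and leaves through the unmatched half-edge $b$. Call $a$ *crowded* if a short walk starts at it. A half-edge that is not crowded can never become so.

For $m>2m_0$ we choose $i$ uniformly. For $m\le2m_0$ we give crowded half-edges weight $K$ and the others weight one. We stop at $m=m_0$, and let $\mathcal F$ be the information revealed by then. Given $\mathcal F$, the remaining matching is uniform.

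For parameters $(z_k,E_k)$, put
$$
\zeta_{kl}=\mu z_kz_l,\qquad \varrho_{kl}=\frac m{N-(N-m)\zeta_{kl}}.
$$

**Proposition 2.1.** There is an event in $\mathcal F$, of probability $1-o(1)$, on which the following holds for all parameters in $\mathcal P$ at distance at least $N^{-2}$ from its boundary. The brackets in (2.4) are analytic and lie in a fixed compact subset of $\mathbb C\setminus(-\infty,0]$. At $m=m_0$,
$$
|M_{ab}|\le3\beta,\qquad \sum_b|M_{ab}|^2\le2\nu,\qquad \sum_a|M_{aa}|^2\le\nu^7,\qquad \|M\|_4\le\tau^{1/3}L^{-1/5}.
$$
Moreover, writing $M_k$ for the matrix at $(z_k,E_k)$,
$$
\begin{aligned}
\operatorname{Tr}M_1&=\frac{Nz_1E_1}{1-z_1^2}\varrho_{11}+O(\tau^{1/3}L^{-1/5}),\\
\operatorname{Tr}M_1M_2&=m\zeta_{12}\varrho_{12}+O(\tau^{2/3}L^{-1/5}),\\
\operatorname{Tr}M_1M_2M_3&=\mu^{3/2}\tau z_1z_2z_3\,\varrho_{12}\varrho_{23}\varrho_{13}+O(\tau L^{-1/5}).
\end{aligned} \tag{2.5}
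$$

## 3. Traces along the elimination

The proof of Proposition 2.1 has five steps. In this section $\mathbb E$ denotes the average over the next pivot, and $\Delta$ the resulting increment.

### Step 1: short walks

A *tangle* is a connected subgraph with at most $5\ell$ edges and more edges than vertices. With probability $1-o(1)$ the full graph has these properties.

- **(G1)** Every ball of radius $k\le5\ell$ contains at most $\mu^k\log^5N$ half-edges.
- **(G2)** There is no tangle, and at most $N^{1/50}$ half-edges lie within distance $5\ell$ of a cycle of length at most $5\ell$.

For (G1), explore the ball breadth first. Each new edge reaches the vertex $v$ with probability at most $(1+N^{-1/2})d_v/N$. So the number $X$ of new half-edges satisfies
$$
\log\mathbb Ee^{\lambda X}\le\lambda\mu(1+N^{-1/2})(1+\lambda\log N)\qquad\text{for }0\le\lambda\le1/\log N.
$$
Iterating this from $\lambda=c\mu^{-k}/\log N$ gives (G1) w.v.h.p. The same comparison, with $\sum d_v^3\le n/c$, shows that the size of the ball of radius $k$ around a uniform half-edge has second moment $O(\mu^{2k})$.

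For (G2), the expected number of tangles is at most $\mu^{5\ell}\log^CN/N$, and that of cycles of length $k$ is $O(\mu^k)$. Now use (G1) and $\mu^{5\ell}\le N^{1/200}$.

Let $T^s_{ab}$ be the sum of $z^k$ over short walks from $a$ to $b$, where $k$ is the number of vertices visited. Let $\hat T_{ab}$ be the same sum with $z$ replaced by its largest modulus on $\mathcal P$. Without tangles there are at most two such walks of each length. So $\hat T_{ab}\le C\mu^{-k/2}$, where $k$ is the least length, and (G1) gives
$$
\sum_b\hat T_{ab}\le N^{1/1000},\qquad \sum_b\hat T_{ab}^2\le\log^CN. \tag{3.1}
$$
Also $\hat T_{aa}\ne0$ for at most $N^{1/50}$ indices. Put $\chi_a=\sum_b\hat T_{ab}^4$ and
$$
\theta_m=\frac{K_m}{m^2}\sum_a\chi_a(1+\chi_a)+\frac{\nu^{-1/4}}m,
$$
where $K_m=1$ for $m>2m_0$ and $K_m=K$ otherwise. With probability $1-o(1)$:

- **(G3)** At most $N^{0.35}$ half-edges are crowded at time $2m_0$, and $\sum_m\theta_m\le\log\log N$.

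Indeed, for $m\ge2m_0$ the unrevealed edges form a uniform subset of the edges of the full graph. Two given edges are both unrevealed with probability at most $(m/N)^2$. Walks whose two ends lie on the same edge are controlled by (G2). So the expected number of crowded half-edges at time $2m_0$ is at most $N^{0.34}$. By the second moment bound on balls, the expectation of $\sum_{m>2m_0}\theta_m$, restricted to (G1) and (G2), is $O(1)$. For $m\le2m_0$ only crowded half-edges have $\chi_a\neq0$, so those terms add $o(1)$.

Under (G3) the law of $i$ has density at most $K_m$ with respect to the uniform law. For $m\le2m_0$ it is a mixture of the uniform law and the uniform law on crowded half-edges, the latter with weight at most $N^{0.36}/m$. A given half-edge is still crowded and unmatched at time $m_0$ with probability at most $e^{-K/6}$. Thus $T^s=0$ at time $m_0$, with high probability.

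### Step 2: the stopping rule

Fix three parameter values, and consider the corresponding matrices $T$ together with their complex conjugates. Put
$$
R=(\nu^5N^2/m)^{1/4},\qquad \omega=R/\sqrt m .
$$
Note that $R^4\ge m$, that $1/R\le\omega$, and that $\omega\le\nu^CL^{-3/4}$.

Let $w_a=\sum_b|T_{ab}|^2$, $F_k=\operatorname{Tr}T_1\cdots T_k$ and $s_{kl}=m^{-1}\operatorname{Tr}T_kT_l$, where $T_1,T_2,\dots$ now denote members of this family. Let $F_k^0$, $k\le3$, be the main terms in (2.5), evaluated at the current $m$. We stop the process when the revealed graph violates (G1)–(G3), or when one of these bounds fails:
$$
\begin{gathered}
|T_{ab}-T^s_{ab}|\le\beta,\qquad w_a\le\nu,\qquad \sum_a|T_{aa}|^2\le\nu^6,\\
\|T\|_4\le R,\qquad |F_k-F_k^0|\le L^{1/100}R^k\quad(k\le3).
\end{gathered} \tag{3.2}
$$
They hold at $m=N$, because the first three traces of $\Omega\Omega^{\mathsf T}-I$ are $0$, $\mu N$ and $\mu^{3/2}\tau$. We will show that w.v.h.p. the process is not stopped by (3.2). Before stopping,
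$$
|T_{ab}|\le C,\qquad |F_1|\le N^{1/3}\log^4N,\qquad |F_3|\le CN,\qquad \big|m^{-1}\|T\|_2^2-1\big|\le2\omega. \tag{3.3}
$$

Call a pivot *forbidden* if it creates a tangle. At such a pivot we set all increments to zero and stop. Both of its half-edges must be close to short cycles, so by (G2) it has probability at most $N^{1/20}/m^2$. Including or excluding these pivots changes each average below by less than its stated error.

At an allowed pivot, at most one of $\hat T_{ij},\hat T_{ii},\hat T_{jj}$ is nonzero, and there is at most one short walk from $i$ to $j$. Hence $|T_{ij}|\le\mu^{-1/2}+o(1)$ and $T_{ii}T_{jj}=o(1)$. This gives the claim about the bracket in (2.4). It also gives
$$
\mathsf C_{ij}=1+O(\varepsilon),\qquad \mathsf C_{ii}=T_{jj}(1+O(\varepsilon)),\qquad \varepsilon=|T_{ij}|+|T_{ii}T_{jj}|. \tag{3.4}
$$
Here $\mathbb E\varepsilon^2\le CK/m$. Given either pivot index, the mean squares of $\varepsilon$ and of the diagonal entry at the other index are at most $\nu^C/m$.

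### Step 3: entries, rows and diagonal

For $x$ in a Hilbert space put $V=(f^2+|x|^2)^{1/2}$. For fixed $p\ge4$, Taylor's formula gives
$$
\mathbb EV'^p\le V^p+pV^{p-1}|\mathbb E\Delta x|+C_p\,\mathbb E\big(V^{p-2}|\Delta x|^2+|\Delta x|^p\big).
$$
We apply this to three families:

- $x=T_{ab}-T^s_{ab}$, with $f=\beta_0:=\ell^3\mu^{-\ell/2}$;
- $x=w_a$, with $f=\nu^{2/3}$;
- the single vector $x=(T_{aa})_a$, with $f=\nu^{5/2}$.

A coordinate whose index is eliminated is given increment zero and then dropped. In each case we show that the sum $\Sigma$ of $V^p$ over the family satisfies
$$
\mathbb E\Sigma'\le(1+C_p\theta_m)\Sigma. \tag{3.5}
$$
Initially $V\le2f$. So (G3) and Markov's inequality, with $p$ large, give $\max V\le N^\delta f$ w.v.h.p. for any $\delta>0$. This improves the first three bounds in (3.2).

*Entries.* We have $\Delta T_{ab}=\sum_{r,r'\in I}\mathsf C_{rr'}T_{ar}T_{br'}$, and
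$$
|\mathbb E\Delta T_{ab}|\le\nu^2m^{-3/2},\qquad \mathbb E|\Delta T_{ab}|^2\le\nu^Cm^{-2}. \tag{3.6}
$$
To see the first bound, note that the $j$-average of $T_{bj}$ is $O(1/m)$, because row sums are one. The averages of $T_{ii}$ and $T_{jj}$ are $O(m^{-1/2})$, by (3.3) and Step 1. The errors in (3.4), and the second bound, follow from Cauchy–Schwarz.

By (3.1), the first two absolute moments of $\Delta T^s_{ab}$ are at most $N^{1/40}m^{-2}$. So only the $p$th power term remains.

At an allowed pivot, $T^{s\prime}$ is given by (2.3) applied to $T^s$, except that concatenated walks longer than $\ell$ are omitted. There are $O(\ell^3)$ of these of each length, since the middle pieces consist of repetitions of one walk from $i$ to $j$, or of a single closed walk. The omitted part is therefore $O(\beta_0)$, and it is supported on at most $N^{1/100}$ pairs $(a,b)$.

Put $g=|T|+\hat T$, entrywise. Up to the symmetries $a\leftrightarrow b$ and $i\leftrightarrow j$, the rest of $\Delta x$ is bounded by constant multiples of
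$$
V_{ai}g_{bj},\qquad V_{jj}g_{ai}g_{bi},\qquad V_{ij}g_{ar}g_{br'},\qquad g_{jj}V_{ai}g_{bi},\qquad g_{jj}V_{ii}g_{ar}g_{br'},
$$
with $r,r'\in I$. We have $\sum_bg_{ab}^p\le C_p(\chi_a+\beta^2\nu)$ and $\sum_jg_{jj}^p\le C_pN^{1/50}$. Take $p$th moments and sum over $a,b$. The first two terms give $C_p\theta_m\Sigma$. The others, and the omitted part, give $C_pN^{1/40}m^{-2}\Sigma$. This proves (3.5).

*Rows.* Let $Z=TT^*-I$. Then $Z\mathbf 1=0$, and the rows of $Z$ have squared norm at most $C\nu R^2$. From (2.3),
$$
\Delta w_a=2\operatorname{Re}\,T_{aI}\mathsf CZ_{Ia}+T_{aI}\mathsf CZ_{II}\mathsf C^*T_{aI}^*.
$$
The leading terms are $T_{ai}Z_{ja}$, $|T_{ai}|^2Z_{jj}$ and their mirror images. The first kind has mean $O(\nu^C\omega/m)$ because the row sums of $T$ and $Z$ are one and zero. So does the second kind, because $\operatorname{Tr}Z=O(\omega m)$. Every other term contains $Z_{ij}$, $\varepsilon$, or a diagonal entry of $T$ at the other pivot index. Hence $|\mathbb E\Delta w_a|\le\nu^C\omega/m$.

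The first part of $\Delta w_a$ is bounded by terms $|T_{ai}Z_{ja}|$ and $|T_{jj}T_{ai}Z_{ia}|$. Use $|Z_{ra}|\le V_r+V_a$ on all but two powers of each. Their total contribution to (3.5) is then at most $C_p\nu^C\omega^2\Sigma/m$.

The second part is bounded by $C|T_{ai}|^2\big(1+w_j+|T_{jj}|^2(1+w_i)\big)$ and its mirror image. The mean of $(1+w_j)^2$ is $O(\nu)$. So the second moment of this part is at most $\nu\log^CN/m\le\nu^{-1/4}V_a^2/m$. Its $p$th moment, summed over $a$, is at most $C_p\theta_m\Sigma$. This proves (3.5).

*Diagonal.* By (3.6), $|\mathbb E\Delta x|\le\nu^2/m$. By (3.4), $|\Delta x|\le\log^CN$ and $\mathbb E|\Delta x|^2\le CK\nu^2/m+C\theta_m|x|^2$. Again (3.5) follows.

### Step 4: traces

We claim that, with $F_4=\operatorname{Tr}T\bar TT\bar T=\|T\|_4^4$,
$$
\begin{aligned}
\mathbb E\Delta F_1&=\tfrac2m(s_{11}-1)F_1+O(\nu^CR/m),\\
\mathbb E\Delta F_2&=2s_{12}^2-4s_{12}+O(\nu^CR^2/m),\\
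\mathbb E\Delta F_3&=\tfrac2m(s_{12}+s_{23}+s_{13}-3)F_3+O(\nu^CR^3/m),\\
\mathbb E\Delta F_4&\le CN^2/m^2+C\nu^4+\nu^C\omega R^4/m.
\end{aligned} \tag{3.7}
$$
We also claim that $|\Delta F_k|\le\nu^CR^{k-1}$ and $\mathbb E|\Delta F_k|^2\le\nu^CR^{2k}/m$, with an extra factor $\omega^2$ in the last bound when $k=4$.

For $k=1$, (2.3) gives $\Delta F_1=\operatorname{tr}\big(\mathsf C(T^2-I)_{II}\big)$. The rows of $T^2-I$ sum to zero, and its off-diagonal pivot entry has mean square $O(KR^4/m^2)$. The diagonal terms $T_{jj}(T^2-I)_{ii}$ and $T_{ii}(T^2-I)_{jj}$ give the main term. The claims then follow from (3.4). The bias of $i$ costs at most $\nu^CN^{0.18}/m\le R/m$.

For $2\le k\le4$, let $\iota=[e_i,e_j]$ and expand
$$
F_k'=\operatorname{Tr}\prod_{l=1}^k\big(T_l+T_l\iota\mathsf C_l\iota^{\mathsf T}T_l\big)\big(I-\iota\iota^{\mathsf T}\big).
$$
Consider a term with $u$ *updates* (factors $\mathsf C_l$) and $v$ *deletions* (factors $\iota\iota^{\mathsf T}$). It is the trace of a product of $u$ matrices $\mathsf C_l$ and $u+v$ blocks $S_{II}$. Each $S$ is a product of consecutive $T$'s, and the lengths of these products add up to $k+u$. Call $\sum(\text{length}-2)_+$ the *order* of the term. The order is $k-1$ for a single update, and at most $k-2$ for every other term.

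A product $S$ of length $l\ge2$ has row and column sums one, and satisfies
$$
|S_{ab}|\le\nu R^{l-2},\qquad \|S\|_2\le R^l,\qquad \sum_a|S_{aa}|^2\le\nu R^{2l-2}\ \ (l\ge3),\qquad \sum_a|S_{aa}|\le R^l\ \ (l\ge4).
$$
So a term of order $o$ is at most $\nu^CR^o$, and its root mean square is at most $\nu^CR^{1+\max(o,1)}/\sqrt m$. There are three cases.

1. *A single update* equals $\mathsf C_{ij}(S_{ij}+S_{ji})+\mathsf C_{ii}S_{ii}+\mathsf C_{jj}S_{jj}$, with $S$ of length $k+1$. By (3.4) its root mean square is at most $\nu^C\omega R^k/\sqrt m$. The off-diagonal part has mean $O(\nu^C\omega R^k/m)$, since the $j$-average of $S_{ij}$ is $(1-S_{ii})/(m-1)$. The diagonal part has mean $O(\nu^CR^k/m)$. When $k=4$, the bound on $\sum|S_{aa}|$ gains a further factor $\omega$.

2. *Other terms containing a block of length one, or a factor $\mathsf C-\sigma$.* That factor has root mean square $\nu^C/\sqrt m$. Cauchy–Schwarz puts the mean within the errors of (3.7).

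3. *The remaining terms* have $\mathsf C=\sigma$ and order exactly $k-u-2v$.
   - Each of the $k$ single deletions has mean $-2F_k/m$, to leading order.
   - A double update $\operatorname{tr}(\sigma S_{II}\sigma S'_{II})$ has mean $2m^{-2}\operatorname{Tr}S\operatorname{Tr}S'$, to leading order. Its off-diagonal part is $O(KR^{k+2}/m^2)$ in mean. In both of these items the bias of $i$ costs $\nu^CR^{k-2}N^{0.36}/m$, and only for $m\le2m_0$, where $N^{0.36}\le\omega R^2$.
   - Terms of order $k-3$ have $u$ odd. They therefore contain an off-diagonal entry, and have mean $O(\nu^CR^{k-1}/m)$.
   - Terms of order $k-4$ are $O(\nu^4)$.

Adding the deletions and double updates gives (3.7). For $k=4$ we use (3.3): adjacent updates cancel the deletions up to $O(\omega R^4/m)$, and opposite updates give $O(|F_3|^2/m^2)$.

Now $|\varrho_{kl}|\le1+CN^{2/3}\log^3N/m$, and one step multiplies $\varrho_{kl}$ by $1+\frac2m(\zeta_{kl}\varrho_{kl}-1)+O(m^{-2})$. So the $F_k^0$ satisfy the first three lines of (3.7) as deterministic recursions. Linearize around them. By (3.2), replacing $s_{kl}$ with $\zeta_{kl}\varrho_{kl}$ in the linear coefficients costs $O(R^k/m)$. The resulting coefficients are deterministic, and their products over any time interval have modulus at most two. Freedman's inequality then gives $|F_k-F_k^0|\le\nu^CR^k$ w.v.h.p.

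Summing the last line of (3.7) in the same way gives
$$
F_4\le CN^2/m+C\nu^4N+\nu^C\omega R^4\le R^4/2.
$$
All of (3.2) has now been improved.

### Step 5: uniformity

Apply the above to all triples from a net of $\mathcal P$ of mesh $N^{-20}$. Suppose $T_m$ is analytic, with bounded entries, on $\mathcal P$ shrunk by $(N-m)N^{-3}$. After shrinking by another $N^{-3}$, Cauchy's estimate makes it $CN^3$-Lipschitz. So (3.2) extends from the net to the whole smaller domain, up to a factor two. The next pivot is then nondegenerate throughout that domain, and $T_{m-2}$ is analytic and bounded there.

By induction this continues to $m=m_0$, where $T^s=0$ and $L^{1/100}R\le\tau^{1/3}L^{-1/5}/4$. Passing from $T$ to $M$ changes each trace by one. This proves Proposition 2.1. ∎

## 4. Moments

From now on $m=m_0$, and $P$ is a uniform matching of $m$ points. Put
$$
\hat M=M/\sqrt m,\qquad \bar u=e^{-\xi_0/2L},\qquad k_*=\lfloor L(\log N)^{7/10}\rfloor.
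$$
A family of deterministic symmetric matrices with zero row sums, closed under complex conjugation, is *admissible* if its members satisfy
$$
|M_{ab}|\le4\beta,\qquad \sum_b|M_{ab}|^2\le L,\qquad \sum_a|M_{aa}|^2\le L^2, \tag{4.1}
$$
$$
\|\hat M\|_2\le\bar u,\qquad \|\hat M\|_4+|\operatorname{Tr}\hat M|\le L^{-2/3},\qquad |\operatorname{Tr}\hat M\hat M'\hat M''|\le CL^{-3/2}. \tag{4.2}
$$
Let $W_+,W_-$ be independent GOE matrices of size $n_*=\lfloor L^3\rfloor$, with off-diagonal variance $1/n_*$. With $\mathsf T_k$ the Chebyshev polynomials of the first kind, define
$$
\Lambda(M)=\sum_{k\le k_*}\frac{\operatorname{Tr}(PM)^k}k,\qquad \Lambda_\pm(u)=\sum_{k\le k_*}\frac{u^k}k\Big(2\operatorname{Tr}\mathsf T_k(W_\pm/2)+n_*\mathbb 1_{k=2}\Big).
$$

**Lemma 4.1.** For admissible $M$, $\ \mathbb E\|(PM)^{k_*}\|^2\le\exp(-c(\log N)^{11/10})$.

**Lemma 4.2.** Fix $q$, and let $M_1,\dots,M_q$ be admissible. Suppose there are signs $\varsigma_l$ and numbers $|u_l|\le\bar u$ such that
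$$
\begin{aligned}
\operatorname{Tr}\hat M_k\hat M_l&=u_ku_l\mathbb 1_{\varsigma_k=\varsigma_l}+O(L^{-7/6}),\\
\operatorname{Tr}\hat M_j\hat M_k\hat M_l&=L^{-3/2}u_ju_ku_l\mathbb 1_{\varsigma_j=\varsigma_k=\varsigma_l}+O(L^{-5/3}).
\end{aligned} \tag{4.3}
$$
Then
$$
\mathbb E\prod_l\Lambda(M_l)=\mathbb E\prod_l\Lambda_{\varsigma_l}(u_l)+O(L^{-1/7}),
$$
and both expectations are $O(\log^qN)$.

Both lemmas rest on one estimate, proved in Steps 1–3.

**Step 1: configurations.** Consider a product of $q$ traces of alternating words in $P$ and admissible matrices. Let the words have lengths $k_1,\dots,k_q$, with sum $k\le CL\log N$. There are $k$ factors $P$, called *links*, and $k$ other factors, called *corners*. Each of the $2k$ summation indices, or *slots*, belongs to one link and one corner.

Group the terms by the partition $\pi$ of the slots into classes of equal value. The expectation vanishes unless the links induce a perfect matching of the blocks of $\pi$. If $\pi$ has $2p$ blocks, it is then $m^{-p}(1+O(k^2/m))$.

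Möbius inversion removes the condition that the blocks take distinct values. The price is a sum over coarsenings $\pi'$ of $\pi$, with coefficients at most $(2k)^{2p-v}$ in modulus, where $v=|\pi'|$.

We call $(\pi,\pi')$ a *configuration*. Its graph $\Gamma$ has the blocks of $\pi'$ as vertices and the corners as edges. Its weight is $m^{-p}S(\Gamma)$ times the two factors just mentioned. Here $S(\Gamma)$ is the unrestricted sum, over vertex labels, of the product of the corner entries.

Since row sums vanish, we may assume that all degrees in $\Gamma$ are at least two. So $v\le k$, and we define the *defect*
$$
h=(2p-v)+(k-v)\ge0.
$$
A vertex is *plain* if it is a block of $\pi$ of size two. At most $6h$ slots lie in other vertices. A component of $\Gamma$ that is a cycle of two plain vertices is a *bigon*, and a cycle of three plain vertices is a *triangle*.

**Step 2: weights.** Let $\omega_0=L^{-2/3}$, and normalize each component of $\Gamma$ by $m^{-1/2}$ per vertex. A cycle then contributes a trace of matrices $\hat M$. By (4.2), a cycle of length $l$ is at most $\bar u^2$ if $l=2$, at most $CL^{-3/2}$ if $l=3$, and at most $\omega_0^l$ otherwise.

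Any other component, with $e$ edges and $e-x$ vertices, contributes at most
$$
\omega_0^e(L^C\beta)^x. \tag{4.4}
$$
To prove this, sum out its vertices of degree two. What remains is a graph with at most $2x$ vertices and at most $3x$ edges. Each edge carries a product of some number $j\ge1$ of matrices; divide it by $(\omega_0\sqrt m)^{j-1}$. By (4.1), the resulting matrix has entries at most $4\beta$, row and column norms at most $\sqrt L$, and a diagonal of Euclidean norm at most $L^2$.

Keep a connected spanning subgraph with exactly one cycle, and bound the other $x$ edges by $4\beta$. Remove the leaves one at a time by Cauchy–Schwarz, at a cost of $\sqrt{mL}$ each. Bound the cycle by the product of the Hilbert–Schmidt norms of its edges, or by $\sqrt mL^2$ if it is a loop. This proves (4.4).

The remaining normalization is $m^{-(2p-v)/2}\le\beta^{2p-v}$. At most $6h$ cycles of length two or three fail to be plain. So a configuration with $t$ bigons, $f$ triangles and $r'$ other corners has weight at most
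$$
C\,\bar u^{2t}\,(CL^{-3/2})^f\,\omega_0^{r'}\,(L^C\beta)^h. \tag{4.5}
$$

**Step 3: counting.** The matching of blocks joins the bigons into strips.

A closed strip exhausts one or two traces. It either glues a trace to itself by a half turn, or glues two traces of equal length $k_l$ in one of $2k_l$ ways. With the weights $1/k_l$ that occur in $\Lambda$, each closed strip contributes a factor $O(\log N)$ after summation over lengths.

Suppose now that there is no closed strip. Delete all bigons and splice the links. This leaves a *reduced* configuration with $r=3f+r'$ corners, the same defect, and $p'\le r/2+h$ pairs of blocks. The number of reduced configurations with given $r,f,h$ is at most
$$
C^r(Cr)^{Ch}\,r^{r/2}/f!. \tag{4.6}
$$
To see this, label the corners, which multiplies the count by $r!$. There are then the following choices.

- The slots in non-plain vertices and in their partner blocks, with all the data concerning them: $(Cr)^{Ch}$ ways.
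- The pairing of the other slots into plain vertices, with $f$ triangles: at most $C^rr!/f!$ ways.
- The matching of the remaining plain vertices and the links between them: at most $2^rr^{r/2}$ ways.
- The starting point and direction of each trace: at most $(2r)^q$ ways.

Dividing by $r!$ gives (4.6).

The original configuration is recovered by distributing $t=(k-r)/2$ bigons among the $p'$ pairs and choosing the starting points. The first can be done in at most
$$
\binom{t+p'-1}{p'-1}\le k^{-1}(Ck/r)^{r/2}k^{2h}
$$
ways. The second can be done in at most $k_1\cdots k_q$ ways.

Now divide each weight by $k_1\cdots k_q$ and sum over all lengths with total $k$. Since $\bar u^{-r}\le C^r$, (4.5) and (4.6) bound the total absolute weight of configurations without closed strips by
$$
\frac{C\bar u^k}k\sum_{f,r',h}\frac{(Ck/L)^{3f/2}}{f!}\Big(\frac{C\sqrt{k/L}}{L^{1/6}}\Big)^{r'}(L^C\beta)^h\le\frac Ck\exp\Big(C(k/L)^{3/2}-\frac{\xi_0k}{2L}\Big). \tag{4.7}
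$$
The terms with $r'+h\ge1$ satisfy the same bound with an extra factor $L^{-1/6}\log N$. For $k\le2qk_*$ we have $\sqrt{k/L}=o(\xi_0)$, so the exponent in (4.7) is at most $-\xi_0k/(4L)$.

*Proof of Lemma 4.1.* The matrix $(PM)^{k_*}P$ is symmetric and has zero row sums. Its $(a,b)$ entry is
$$
\tfrac12N^3\operatorname{Tr}\big((PM)^{k_*}PM_\star\big),\qquad M_\star=N^{-3}\Pi(e_ae_b^{\mathsf T}+e_be_a^{\mathsf T})\Pi.
$$
Adding $M_\star$ to the family keeps it admissible. Apply (4.7) and the count of closed strips to the second moment of this trace. The result is at most $N^Ce^{-c\xi_0k_*/L}$, and $\xi_0k_*/L\asymp(\log N)^{11/10}$. ∎

*Proof of Lemma 4.2.* Summing (4.7) over $k$ bounds the left side by $C\log^qN$. It also shows that, up to $O(L^{-1/6}\log^{q+1}N)$, only configurations made of bigons and triangles contribute.

The GOE side has an expansion over the same configurations. Let $G$ be a GOE matrix of size $n_*+n'$, with off-diagonal variance $1/n_*$ and upper left block $W$. Let $J=\operatorname{diag}(I_{n_*},-\frac{n_*}{n'}I_{n'})$. As $n'\to\infty$, a Schur complement shows that, in probability,
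$$
\det(I-uGJ)\to e^{-n_*u^2/2}\det(I-uW+u^2).
$$
Taking logarithms,
$$
\operatorname{Tr}(GJ)^k\to2\operatorname{Tr}\mathsf T_k(W/2)+n_*\mathbb 1_{k=2}.
$$
By Wick's formula, the joint moments of $\operatorname{Tr}(GJ)^k$ are sums over configurations of defect zero, in which a cycle of length $l$ has weight $n_*^{-l/2}\operatorname{Tr}J^l$. This weight is zero for $l=1$, and tends to $n_*^{1-l/2}$ for $l\ge2$. In particular all moments stay bounded, so they converge.

Thus $\mathbb E\prod\Lambda_{\varsigma_l}(u_l)$ is a sum over defect-zero configurations. A cycle of length $l\ge2$ has weight $n_*^{1-l/2}\prod u$ if all its corners have the same sign. All other cycles have weight zero. These weights also satisfy (4.5), so again only bigons and triangles matter.

Finally, replace the weights of bigons and triangles one at a time, using (4.3). There are at most $qk_*$ bigons. The number $f$ of triangles is absorbed into the constant in (4.7). So the two sums differ by $O(L^{-1/6}\log^{q+1}N)$. ∎

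## 5. Complex points

*Proof of Theorem 1.3.* Condition on the event of Proposition 2.1. Take $E=0$ and $|z|=z_+(x)$ with $|x-\xi_0|\le1$. By (2.5),
$$
\|\hat M\|_2^2=1-2x/L+O(L^{-6/5}),
$$
and the family $\{M,\bar M\}$ is admissible.

The function $\|(PM)^{k_*}\|^2$ is subharmonic in $z$. So Lemma 4.1 and the mean value inequality show that, w.v.h.p., $PM$ has spectral radius less than one at every point of the circle $|z|=z_+(\xi_0)$. On that circle $\det(I-PM)$ does not vanish, and it has winding number zero.

The same is true of every bracket in (2.4), by Proposition 2.1. By (2.2), $\det(I-zB)$ therefore has the winding number of $1-z\mu$, which is one. So it has exactly one zero in the closed disk. This proves the theorem for the configuration model. Simple graphs are treated at the end of the next section. ∎

## 6. Real points

We continue to condition on the event of Proposition 2.1. For a sign $\varsigma$ and complex numbers $x,\xi$ with
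$$
|x|\le\log N,\qquad |\xi|\le2\log N,\qquad \operatorname{Re}\xi\ge\xi_0-1,
$$
let $M$ be the reduced matrix at $z=z_\varsigma(x)$, $E=E(x^2-\xi^2)$. For parameters of equal sign, (2.5) becomes
$$
\begin{aligned}
\operatorname{Tr}M&=\varsigma\tau^{1/3}\big(x^2-\xi^2+O(L^{-1/5})\big),\\
\operatorname{Tr}M_1M_2-m&=-\tau^{2/3}\big(x_1+x_2+O(L^{-1/5})\big),\\
\operatorname{Tr}M_1M_2M_3&=\varsigma\tau\big(1+O(L^{-1/5})\big).
\end{aligned} \tag{6.1}
$$
For mixed signs, some $\varrho_{kl}$ is $O(m/N)$, and only the error terms of (2.5) remain.

### 6.1. Removing the first trace

The trace of $M$ is too large for (4.2). A Möbius transformation removes it. On $\mathbf 1^\perp$ define
$$
\varpi=\varsigma\tau^{-1/3}(x-\xi),\qquad \widetilde M=(M-\varpi)(I-\varpi M)^{-1}=M+\varpi(M^2-I)(I-\varpi M)^{-1},
$$
and set $\widetilde M\mathbf 1=0$. Since $P^2=I$, on $\mathbf 1^\perp$ we have
$$
(I+\varpi P)(I-PM)=(I-P\widetilde M)(I-\varpi M). \tag{6.2}
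$$
Here $\|\varpi M\|_4\le CL^{-1/5}\log N$. Expanding in $\varpi$, and bounding words of length four or more by $\|M\|_4$, gives
$$
\begin{aligned}
\operatorname{Tr}\widetilde M&=\operatorname{Tr}M+\varpi(\operatorname{Tr}M^2-m)+\varpi^2\operatorname{Tr}M^3+O(\tau^{1/3}L^{-1/2}),\\
\operatorname{Tr}\widetilde M_1\widetilde M_2&=\operatorname{Tr}M_1M_2+\varpi_1\operatorname{Tr}M_1^2M_2+\varpi_2\operatorname{Tr}M_1M_2^2+O(\tau^{2/3}L^{-1/2}),\\
\operatorname{Tr}\widetilde M_1\widetilde M_2\widetilde M_3&=\operatorname{Tr}M_1M_2M_3+O(\tau L^{-1/2}).
\end{aligned}
$$
By (6.1), the main terms in the first line cancel. For equal signs the second line is $m-\tau^{2/3}(\xi_1+\xi_2)$ to leading order.

The entries of $\widetilde M-M$ are $O(\nu|\varpi|)$, and its rows have norm $o(\sqrt\nu)$. Hence the matrices $\widetilde M$ form an admissible family. They satisfy (4.3) with
$$
u=\varsigma e^{-\kappa},\qquad \kappa=2\operatorname{arsinh}(\xi/2L).
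$$
Note that $u$ does not depend on $x$.

The two extra factors in (6.2) are explicit. By (6.1),
$$
\begin{aligned}
\log\frac{\det(I-\varpi M)}{\det(I+\varpi P)}&=-\varpi\operatorname{Tr}M-\frac{\varpi^2}2(\operatorname{Tr}M^2-m)-\frac{\varpi^3}3\operatorname{Tr}M^3+O(L^{-1/2})\\
&=-\frac23\xi^3+x\xi^2-\frac{x^3}3+O(L^{-1/6}).
\end{aligned}
$$
By Lemma 4.1 and subharmonicity, w.v.h.p.
$$
\|(P\widetilde M)^{k_*}\|\le e^{-c(\log N)^{11/10}}
$$
for all real $|x|\le\xi_0$ and all $\xi$ on the segment
$$
\gamma=\{\xi_0+iv:|v|\le\log N\}.
$$
On this event $-\Lambda(\widetilde M)$ equals $\log\det(I-P\widetilde M)$ up to a negligible error. Combining this with (2.1), (2.2) and (2.4), we obtain on $\gamma$
$$
\log\det\big(H(z_\varsigma(x))-E(x^2-\xi^2)\big)=\phi(\xi^2)-\tfrac23\xi^3-\Lambda(\widetilde M)+O(L^{-1/6}). \tag{6.3}
$$
The function $\phi(a)$ is analytic and $O(N)$ for $|a|\le4\log^2N$.

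### 6.2. Eigenvalues beyond the contour

On the same event, take $x$ real and $\xi=\xi_0$, so that all matrices are real. We count the eigenvalues of $H(z)$ below $E$ by computing the signature of $P-T^0$ in two ways.

First, the two Schur complements behind (2.1) give
$$
\operatorname{sig}(P-T^0)=-2\varsigma\cdot\#\{\text{eigenvalues of }H(z)\text{ below }E\}.
$$

Second, we follow the elimination. The direction $\mathbf e$ contributes $\operatorname{sgn}(1-\bar t)=-\varsigma$. Each pivot block $\sigma-T_{II}$ has negative determinant, and so contributes zero. By (6.2), $P-M$ can be deformed to $P-\widetilde M$ on $\mathbf 1^\perp$ through invertible symmetric matrices, by varying $\varpi$. Since $P\widetilde M$ has spectral radius less than one, $P-\widetilde M$ can be deformed in the same way to $P$. On $\mathbf 1^\perp$ the signature of $P$ is $-1$.

So $\operatorname{sig}(P-T^0)=-\varsigma-1$. There is exactly one eigenvalue below $E(x^2-\xi_0^2)\le0$ when $\varsigma=+$, and none when $\varsigma=-$. This proves the last assertion of Theorem 1.2. It also shows that $a_k^\varsigma(x)<\xi_0^2$ for all $k$.

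### 6.3. Laplace transforms

Fix $t>0$ and let $\mathcal L_x^\varsigma(t)=\sum_ke^{ta_k^\varsigma(x)}$. As $\xi$ runs over $\gamma$, the point $a=\xi^2$ runs along a parabola through $\xi_0^2$. At its two ends, $|e^{ta}|\le e^{-(t/2)\log^2N}$.

Apply Cauchy's formula to each linear factor of the determinant in (6.3). The omitted eigenvalue lies outside the parabola. So, up to a negligible error, $\mathcal L_x^\varsigma(t)$ is $(2\pi i)^{-1}\int_\gamma e^{t\xi^2}\,d\log\det$. The term $\phi$ is negligible, as one sees by moving the path to the chord joining its ends. Integrating by parts,
$$
\mathcal L_x^\varsigma(t)=\frac1{2\pi i}\int_\gamma\Big(\tfrac23\xi^3+\Lambda(\widetilde M)\Big)\,d\big(e^{t\xi^2}\big)+O(L^{-1/7}). \tag{6.4}
$$
We have used $e^{t\xi_0^2}=N^{o(1)}$, which is the reason for the choice of $\xi_0$.

The GOE satisfies the same identity. By Ledoux and Rider (2010),
$$
\mathbb P(\|W\|\ge2+s)\le Ce^{-cn_*s^{3/2}},\qquad 0<s\le1.
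$$
So w.v.h.p. $\|W_\varsigma\|\le2+\xi_0^2/(4L^2)$. On this event, for $\xi\in\gamma$,
$$
\log\det\big(2+\xi^2/L^2-\varsigma W_\varsigma\big)=n_*\big(\kappa+\tfrac12e^{-2\kappa}\big)-\Lambda_\varsigma(u)
$$
up to a negligible error. The even part of the first term is analytic in $\xi^2$, and its odd part is $-\frac23\xi^3+O(L^{-1/2})$. Hence (6.4) holds for the points $L^2(\lambda_k(\varsigma W_\varsigma)-2)$ below $\xi_0^2$, with $\Lambda_\varsigma(u)$ in place of $\Lambda(\widetilde M)$.

*Proof of Theorem 1.2.* Take a product of finitely many of the integrals (6.4) at $x=0$, with any signs and any $t_j>0$. By Lemma 4.2, its expectation differs from the GOE value by at most $L^{-1/7}N^{o(1)}$.

The exceptional events do not affect this. They have probability $O(N^{-D})$ for all $D$. The integrals have moments $N^{o(1)}$, and the Laplace sums, restricted to points below $\xi_0^2$, are at most $N^{1+o(1)}$.

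For the GOE, the expectations $\mathbb E\prod_j\sum_ke^{t_ja_k}$ converge to those of the $\mathrm{Airy}_1$ process [Soshnikov (1999)]. They are the Laplace transforms of the moment measures of the point process. So the moment measures of our two processes converge to those of two independent $\mathrm{Airy}_1$ processes, with uniform exponential decay at $+\infty$. These processes are determined by their correlation functions, being Pfaffian with locally bounded kernels. The convergence in law at $x=0$ follows, conditionally on $\mathcal F$.

Next, the GOE side of Lemma 4.2 does not involve $x$. Expanding a square therefore gives
$$
\mathbb E\big|\Lambda(\widetilde M(x,\xi))-\Lambda(\widetilde M(0,\xi))\big|^2\le CL^{-1/7}
$$
for all complex $|x|\le\log N$ and $\xi\in\gamma$. The difference is analytic in $x$. By the mean value inequality and (6.4),
$$
\sup_{|x|\le\xi_0}|\mathcal L_x^\varsigma(t)-\mathcal L_0^\varsigma(t)|\to0\quad\text{in probability, for each }t>0.
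$$
Pass to a subsequence, and use a Skorokhod representation, so that this convergence and the one at $x=0$ hold almost surely for all rational $t$. For any choice of points $x_N\in[-\xi_0,\xi_0]$, the continuity theorem for Laplace transforms gives $a_k^\varsigma(x_N)-a_k^\varsigma(0)\to0$. This is the required uniformity.

It remains to treat simple graphs. Under (1.1), the configuration model is simple with probability bounded below [Janson (2009)], and conditionally on being simple it is uniform. Statements holding with probability $1-o(1)$, such as Theorem 1.3, therefore carry over.

For the convergence in law, note that the expected number of edges in loops or multiple edges is $O(1)$. So, except with probability $O(m_0/N)$, all of them are revealed by time $2m_0$. The event that the graph is simple thus differs from an event in $\mathcal F$ by probability $o(1)$. Since the convergence was proved conditionally on $\mathcal F$, it carries over as well. ∎

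## 7. Open questions

We have not found the law of the second largest *modulus* among the eigenvalues of $B$. Theorem 1.1 shows that the exponent $1/3$ in Theorem 1.3 cannot be improved. However, our bound on the non-real eigenvalues misses the scale $n^{-1/3}$ by a factor $\log^{2/5}n$. We expect them to be $o(n^{-1/3})$ from the disk. The second largest modulus would then be attained on the real axis whenever a real eigenvalue leaves the disk. This would be the opposite of the real Ginibre ensemble, where Rider and Sinclair showed that the complex points eventually prevail.

A second question is the behaviour of the non-real eigenvalues on their own scale. For irregular degrees we expect them to leave the disk by an amount of order $\sqrt{\log n/n}$.

Finally, Theorem 1.1 describes a graph with no communities. It suggests that the spectral transition in the sparse block model takes place in a window of width $n^{-1/3}$ around the Kesten–Stigum threshold, with a spiked Airy law inside that window.
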